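\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\TV}{TV}
\newcommand{\E}{\mathbb E}
\setlist{topsep=3pt,itemsep=2pt,parsep=0pt}
\title{Sampling Perfect Matchings in Parallel\\ from One Round of Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The classical way to sample a perfect matching by counting picks one
edge at a time and counts again after every choice. We show that one
round of crude counts is enough, in every graph. Let $G$ be a weighted
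graph on $n$ vertices, and suppose that the total weight of the perfect
matchings of $G$ and of each $G-u-v$ is known within a polynomial
factor. Then a perfect matching can be sampled, and the total weight
estimated, with inverse-polynomial error in $O(\log^3n)$ parallel time.
The algorithm uses $n^{O(\log n)}$ processors, and polynomially many
when $G$ is bipartite.

It follows that every perfect matching distribution has a sampling
circuit of polylogarithmic depth and quasi-polynomial size. On every
class of graphs closed under vertex deletion, crude counting, accurate
counting, and sampling are equivalent for quasi-RNC. When no counts are
supplied, the method takes nearly linear parallel time. The main tool
is an entropy inequality: exchanging alternating paths between two
configurations contracts relative entropy by an absolute constant, even
when the two use different weights for their defects.
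\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Sorting $n$ random keys yields a uniform permutation in logarithmic
parallel time. If some values are forbidden at some positions, the
permutations that remain are the perfect matchings of a bipartite
graph, and nothing comparable is known. Mulmuley, Vazirani, and
Vazirani \cite{MVV87} showed how to \emph{find} a perfect matching in
polylogarithmic time and asked whether one can also be \emph{sampled}
that fast. Huang \cite{Hua26} recently determined how rounds trade
against shared randomness for uniform permutations, with computation
free, and proposed perfect matchings as a next target. Here we take up
that target and charge for the computation.

Markov chains are the first route to a sample. They give
polynomial-time algorithms when near-perfect matchings are not too
numerous \cite{JS89}, for all bipartite graphs \cite{JSV04}, and, by a
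recent result of OpenAI, for all graphs \cite{Ope26,LM26}. These chains
make polynomially many successive moves, and there are obstacles to
simulating their trajectories in parallel \cite{Ten95}. Even for
matchings of unrestricted size at a fixed activity, the best published
depth on dense graphs is $\widetilde O(\sqrt n)$ \cite{MY26}.

Counting is the second route. The reduction of Jerrum, Valiant, and
Vazirani \cite{JVV86} uses linearly many adaptive rounds of accurate
counts. For arbitrary distributions $\widetilde O(\sqrt n)$ rounds
suffice \cite{ABC25} and $\widetilde\Omega(n^{1/3})$ are necessary
\cite{AGR24}. Polylogarithmically many suffice under a stability
condition \cite{AHL23}, which perfect matchings violate already on a
long cycle. Planar perfect matchings can be counted in polylogarithmic
time, yet the time to sample them has come down only from
$\widetilde O(n^{1/2})$ to $\widetilde O(n^{1/4})$
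\cite{ABTV23,AGR24,ABC25}. This leads to our question:
\begin{quote}
\emph{How much counting does it take to sample a perfect matching of an
arbitrary graph in polylogarithmic time?}
\end{quote}

We work with weighted graphs and a randomized PRAM
(Section~\ref{sec:model}). The \emph{two-hole ratio} of $u$ and $v$ is
the total weight of the perfect matchings of $G-u-v$ divided by that of
$G$.

\paragraph{Results.}
It suffices to know the two-hole ratios within a polynomial factor
(Theorem~\ref{thm:main} and Table~\ref{tab:results}). The counts are
fixed in advance, and the algorithm uses them only to choose one
scaling factor for each vertex. No assumption is made on the graph or
on the size of its ratios.

\emph{Circuits.} In the complexity of sampling \cite{Vio12} a sampler
may depend arbitrarily on its target, so the scaling can be built in.
Every perfect matching distribution therefore has a sampler of
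polylogarithmic depth and quasi-polynomial size. For permutations with
arbitrary restrictions and weights on their positions, the size is
polynomial (Corollary~\ref{cor:circuits}).

\emph{Counting and sampling.} For perfect matchings, the equivalence of
counting and sampling survives the passage to polylogarithmic time, and
so does the improvement of a crude approximation to an accurate one
(Corollary~\ref{cor:equivalence}). Planar graphs are one class to which
this applies (Corollary~\ref{cor:planar}).

\emph{Without counts.} The sampler can also learn its own scaling. This
gives nearly linear parallel time for sampling and approximate counting
in all graphs (Theorem~\ref{thm:nocounts}).

These results stop short of answering the question of \cite{MVV87} in
two respects. We do not find the scaling in polylogarithmic time for
every graph, and for nonbipartite graphs the number of processors is
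quasi-polynomial.

\begin{table}[t]
\caption{Sampling a perfect matching with inverse-polynomial error. The
earlier algorithms use polynomial work.}
\label{tab:results}
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lllll@{}}
\toprule
Graphs & Given & Time & Processors & Earlier bound\\
\midrule
all & crude ratios & $O(\log^3n)$ & $n^{O(\log n)}$
 & $\widetilde O(\sqrt n)$ rounds of counts \cite{ABC25}\\
bipartite & crude ratios & $O(\log^2n)$ & $n^{O(1)}$
 & $\widetilde O(\sqrt n)$ rounds of counts \cite{ABC25}\\
planar & nothing & $\log^{O(1)}n$ & $n^{O(\log n)}$
 & time $\widetilde O(n^{1/4})$ \cite{ABC25}\\
all, unweighted & nothing & $O(n\log^4n)$ & $n^{O(\log n)}$
 & polynomial time \cite{Ope26}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Techniques.}
We allow defects in a matching and lower their weight along a short
ladder of distributions, by a constant factor at each step. Neighboring
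distributions are then nearly disjoint, which rules out rejection
sampling. We pass between them by a \emph{crossover}, which exchanges
alternating paths and cycles between two configurations. Crossovers of
matchings go back to Rabinovich, Sinclair, and Wigderson \cite{RSW92},
and cluster exchanges between replicas with different parameters to
Swendsen and Wang \cite{SW86}. When the parameters agree, entropy
contraction follows from symmetry and subadditivity (cf.\ \cite{CS18}).
We prove it when they differ by a small constant factor, by reading the
alternating paths as a conversation between two parties.

For nonbipartite graphs, reweighting unmatched vertices is not enough
to make the classical chain work \cite{SVW18}. We use two ideas of
\cite{Ope26}: a suitably scaled graph can be completed by edges of
bottleneck weight, and its edges can be routed through the resulting
hierarchy. We reprove what is needed. The ladder then follows a
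centroid decomposition of the hierarchy, so that no alternating path
meets more than two defects whose weight is changing. Defects and
parity constraints of this kind appear in McQuillan's work on Holant
problems \cite{McQ13}.

\section{Model and preliminaries}\label{sec:model}

Logarithms are natural unless a base is shown. We write $D(\mu\Vert\nu)$
for relative entropy and $\TV$ for total variation distance. Let $V$ be
a set of even size $n\ge4$, and let $w$ assign a nonnegative weight to
each unordered pair in $V$. The \emph{support} of $w$ is the graph of
pairs with positive weight. A matching $M$ has weight
$w(M)=\prod_{e\in M}w_e$, and the vertices it misses are its
\emph{holes}. Let $Z_w(S)$ be the total weight of the matchings with
hole set $S$, and put $Z_w=Z_w(\varnothing)$. We assume $Z_w>0$. The
target distribution on perfect matchings and the two-hole ratios are
\[
 P_w(M)=\frac{w(M)}{Z_w},\qquad g_w(u,v)=\frac{Z_w(\{u,v\})}{Z_w}.
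\]

\paragraph{Algorithms and scalings.}
Algorithms run on a randomized PRAM and have rational inputs. The
parameter $N$ is a known upper bound on $n$, on the input length, on
$1/\varepsilon$, and on the factor by which the supplied estimates may
be wrong. A sampler may report failure, which counts toward its error
$\varepsilon$. Quasi-RNC means randomized polylogarithmic time on
quasi-polynomially many processors.

A \emph{scaling} $y\in(0,\infty)^V$ replaces $w_{uv}$ by
$w^y_{uv}=y_uy_vw_{uv}$. It preserves $P_w$, multiplies $Z_w$ by
$\prod_uy_u$, and divides $g_w(u,v)$ by $y_uy_v$. We call $w$
\emph{$K$-balanced} if
\begin{equation}\label{eq:balanced}
 1/K\le\max_{v\ne u}g_w(u,v)\le K\qquad\text{for every }u\in V.
\end{equation}

\begin{proposition}[Balancing]\label{prop:balance}
From numbers $\hat g$ with $g_w/N\le\hat g\le Ng_w$, a scaling that
makes $w$ $16N$-balanced can be computed in time $O(\log^2N)$ on
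$N^{O(1)}$ processors.
\end{proposition}

This is Ruiz's equilibration \cite{Rui01} applied to $\hat g$
(Appendix~\ref{app:trees}).

\paragraph{Networks and crossovers.}
A \emph{network} is a multigraph in which some edges are
\emph{dangling}, that is, have only one endpoint. Every edge carries a
bit. Every vertex carries a constraint on its incident bits, such that
any two assignments satisfying it differ in zero or two bits. We use
two such constraints: exactly one bit equals $1$, or at most three bits
have a prescribed parity. Two solutions $X,Y$ of a network differ on
disjoint \emph{components}, each of which is a cycle or a path between
two dangling edges. Exchanging the values of $X$ and $Y$ on a component
$C$ gives two solutions $X^C,Y^C$.

Let $\mu(X)\propto\prod_i\alpha_i^{X_i}$ and
$\sigma(X)\propto\prod_i\tilde\alpha_i^{X_i}$ be distributions on the
solutions, with positive weights. They are \emph{$\delta$-adjacent} if
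$\alpha_i$ and $\tilde\alpha_i$ are within a factor $1+\delta$ on
dangling edges and equal on all other edges. The \emph{crossover} of
$(X,Y)$ exchanges each component $C$ independently with probability
$\beta_C/(1+\beta_C)$, where
\begin{equation}\label{eq:beta}
 \beta_C=\frac{\mu(X^C)\,\sigma(Y^C)}{\mu(X)\,\sigma(Y)}
 \in\bigl[(1+\delta)^{-2},(1+\delta)^2\bigr].
\end{equation}
The ratio $\beta_C$ depends only on the values at the dangling edges of
$C$. Pointer jumping finds the components, so a crossover takes
logarithmic time.

\begin{lemma}[Crossovers contract entropy]\label{lem:crossover}
There are absolute rational constants $c,\delta\in(0,1)$ with the
following property. Let $\mu,\sigma$ be $\delta$-adjacent on any
network. If $X\sim\mu'$ and $Y\sim\sigma'$ are independent solutions,
then the law $\mu''$ of the first output of their crossover satisfies
\[
 D(\mu''\Vert\mu)\le(1-c)\bigl[D(\mu'\Vert\mu)+D(\sigma'\Vert\sigma)\bigr].
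\]
\end{lemma}

The constants $c$ and $\delta$ are fixed from now on. For the proof
(Appendix~\ref{app:crossover}), reveal the two outputs one component at
a time, with each output announcing its own bits. The relative entropy
of the pair splits into a share for each speaker. Exchanging a
component interchanges the speakers on it and changes the measure only
by the factor \eqref{eq:beta}. A martingale estimate shows that the two
shares are therefore comparable. A constant fraction of the relative
entropy is thus discarded with the second output.

\section{Sampling from crude counts}\label{sec:main}

\begin{theorem}[One round of counting]\label{thm:main}
There is an algorithm that takes $w$ and $\varepsilon$, together with
either
\begin{enumerate}[label=\textup{(\roman*)}]
\item numbers $\hat g$ with $g_w/N\le\hat g\le Ng_w$, or
\item a scaling that makes $w$ $N$-balanced.
\end{enumerate}
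It returns a sample within total variation $\varepsilon$ of $P_w$, and
a number that lies in $(1\pm\varepsilon)Z_w$ with probability at least
$1-\varepsilon$. It runs in time $O(\log^3N)$ on $N^{O(\log n)}$
processors. If the support of $w$ is bipartite, it runs in time
$O(\log^2N)$ on $N^{O(1)}$ processors.
\end{theorem}

The proof has three steps. Proposition~\ref{prop:balance} turns the
estimates into a scaling, Theorem~\ref{thm:tree} turns the scaling into
a tree, and Theorem~\ref{thm:ladder} samples and counts from the tree.
We first record the consequences.

\begin{corollary}[Sampling circuits]\label{cor:circuits}
Let the weights have $n^{O(1)}$ bits and let $\varepsilon\ge n^{-O(1)}$.
Some Boolean circuit of bounded fan-in, depth $\log^{O(1)}n$, and size
$n^{O(\log n)}$ maps uniform bits to a distribution within
$\varepsilon$ of $P_w$. For bipartite supports the size is $n^{O(1)}$.
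\end{corollary}

\begin{proof}
Fix $w$ and its two-hole ratios as inputs in Theorem~\ref{thm:main},
and simulate the PRAM by a circuit.
\end{proof}

\begin{corollary}[Counting is equivalent to sampling]
\label{cor:equivalence}
Consider a class of graphs closed under vertex deletion, with arbitrary
positive rational edge weights. If one of the following problems is in
quasi-RNC on this class, then all three are.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Estimate $Z_w$ within some quasi-polynomial factor.
\item Sample from $P_w$ with any inverse-polynomial error.
\item Estimate $Z_w$ with any inverse-polynomial relative error.
\end{enumerate}
For a class of bipartite graphs the same holds for RNC, with a
polynomial factor in \textup{(a)}.
\end{corollary}

\begin{proof}
Given (a), discard the graphs $G-u-v$ without a perfect matching
\cite{MVV87}, estimate the remaining counts in parallel, and apply
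Theorem~\ref{thm:main}. This gives (b) and (c), and (c) implies (a).
Nonadaptive annealing gives (c) from (b); see \cite{HKL26} for
efficient versions. Draw a perfect matching $M_0$, and multiply the
weights outside $M_0$ by $(1+1/n)^{-j}$ for $j=0,1,\ldots$. After
polynomially many steps the total weight is within a factor
$1+\varepsilon/2$ of $w(M_0)$. Each ratio of consecutive totals is the
mean of a variable in $[1/e,1]$, and all these means can be estimated
at once.
\end{proof}

\begin{corollary}[Classes with parallel counting]\label{cor:planar}
Weighted perfect matchings of planar graphs, and uniform perfect
matchings of $K_{3,3}$-minor-free and of $K_5$-minor-free graphs, can
be sampled in polylogarithmic time on $N^{O(\log n)}$ processors. For
bipartite graphs in these classes $N^{O(1)}$ processors suffice.
\end{corollary}

\begin{proof}
The classes are closed under vertex deletion, and exact counting in
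them is in NC \cite{Kas67,Csa76,Vaz89,STW16}. Apply
Theorem~\ref{thm:main}(i).
\end{proof}

\section{Tree certificates}\label{sec:trees}

Let $T$ be a tree with leaf set $V$ and at most $n$ internal nodes. We
call its edges \emph{links}. Give each link $f$ a number
$\theta_f\in(0,1]$, and let $\theta_{uv}$ be the product of these
numbers along the path from $u$ to $v$. This is a \emph{tree
certificate} for $w$ with \emph{slack} $\eta\in(0,1]$ if
\begin{equation}\label{eq:certificate}
 w_{uv}\le\theta_{uv}\ \text{ for all }u\ne v,
 \qquad\text{and}\qquad Z_{w+\eta\theta}\le4Z_w.
\end{equation}
The tree dominates the graph, and a small multiple of it can be added
at little cost.

\begin{theorem}[Balanced weights have certificates]\label{thm:tree}
Let $w$ be $K$-balanced with $K\le16N$. Then a positive multiple of $w$
has a tree certificate with slack $N^{-O(1)}$. The multiple, the
certificate, and the slack can be computed in time $O(\log^2N)$ on
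$N^{O(1)}$ processors. If the support is bipartite, the tree is a star.
\end{theorem}

The tree is the hierarchy of connected components formed by the edges
above a weight threshold. The second condition in
\eqref{eq:certificate} is essentially the completion bound of
\cite{Ope26}; Appendix~\ref{app:trees} gives a short proof. Allow holes
with a small weight. If $uv$ is a heavy edge, then a hole at $u$ and a
hole at $v$ induce almost the same law on the other holes. These errors
add along a path of heavy edges. The two ends of such a path are
therefore rarely holes together, so a new heavy edge between them is
rarely used.

\section{A ladder of crossovers}\label{sec:ladder}

A \emph{ranking} of height $h$ gives each internal node of $T$ a rank
in $[h]$, so that the path between any two nodes of equal rank contains
a node of smaller rank. Repeatedly removing centroids finds a ranking
with $h\le1+\log_2n$ in time $O(\log^2n)$. A star has $h=1$.

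\begin{theorem}[Sampling from a certificate]\label{thm:ladder}
Given a tree certificate for $w$ with slack $N^{-O(1)}$ and a ranking
of height $h$, one can sample from $P_w$ and estimate $Z_w$, with the
guarantees of Theorem~\ref{thm:main}, in time $O(h\log^2N)$ on
$N^{O(h)}$ processors.
\end{theorem}

\paragraph{Wires and defects.}
Replace each pair $e=uv$ with $w_e>0$ by a \emph{wire}, which has one
bit $s_{e,f}$ for each link $f$ on the path from $u$ to $v$. Give that
bit the weight $\theta_{e,f}=\theta_f$, and then multiply the weight of
one bit of the wire by $w_{uv}/\theta_{uv}$. Thus
$\theta_{e,f}\le\theta_f$ and $\prod_f\theta_{e,f}=w_e$. A \emph{state}
is an assignment $s$ of all these bits such that
\begin{enumerate}[label=(S\arabic*)]
\item on each link incident to a leaf, exactly one bit equals $1$;
\item on each link, the number of bits equal to $1$ has the parity of
the number of leaves on either side of the link.
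\end{enumerate}
A wire has a \emph{defect} at an internal node $a$ on its path if its
two bits next to $a$ differ. By (S2), the number $d_a(s)$ of defects at
$a$ is even. For $\lambda=(\lambda_a)$ define
\[
 W_\lambda(s)=\prod_{e,f}\theta_{e,f}^{\,s_{e,f}}
              \prod_a\lambda_a^{d_a(s)},\qquad
 \mathcal W_\lambda=\sum_sW_\lambda(s),\qquad
 \pi_\lambda=W_\lambda/\mathcal W_\lambda .
\]
The states without defects are the perfect matchings, with their
original weights. At $\lambda\equiv1$ the links are independent, and
$\pi_\lambda$ is easy to sample. Let $k=O(\log N)$ be the least integer
for which $\lambda_*=(1+\delta)^{-k}$ satisfies
$n^8\lambda_*^2\le\eta/4$.

\begin{lemma}[Defects are rare]\label{lem:rare}
At $\lambda\equiv\lambda_*$, a state drawn from $\pi_\lambda$ has no
defect with probability at least $1/8$.
\end{lemma}

\paragraph{The ladder.}
Start from $\lambda\equiv1$. For $i=h,h-1,\ldots,1$, take $k$ steps,
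each of which divides $\lambda_a$ by $1+\delta$ at all nodes of rank
$i$. This gives distributions $\pi_0,\ldots,\pi_J$ with $J=hk$, ending
at $\lambda\equiv\lambda_*$.

\begin{lemma}[Consecutive rungs]\label{lem:adjacent}
For each $j\in[J]$ there is a network of size $n^{O(1)}$ whose
solutions are in bijection with the states, and on which $\pi_j$ and
$\pi_{j-1}$ are $\delta$-adjacent. The bijection is computable in time
$O(\log n)$ in both directions.
\end{lemma}

The order of the ladder matters here. A node with $\lambda_a=1$ makes
its branches independent, so each independent piece contains at most
one node whose weight is changing. The parity constraint at that node
is implied by the others, and its defects can be left dangling. Both
lemmas are proved in Appendix~\ref{app:ladder}.

\paragraph{The sampler.}
Define a procedure $\mathsf S(j,\ell)$ for $0\le j\le J$ and
$\ell\ge0$. If $j=0$ or $\ell=0$, it returns a sample of $\pi_0$.
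Otherwise it runs
\[
 X\leftarrow\mathsf S(j,\ell-1),\qquad Y\leftarrow\mathsf S(j-1,\ell)
\]
independently and in parallel. It returns the first output of the
crossover of $(X,Y)$ for $\mu=\pi_j$ and $\sigma=\pi_{j-1}$.

Let $E(j,\ell)$ be the relative entropy of the returned law with
respect to $\pi_j$. Then $E(0,\ell)=0$. Every state has probability at
least $\exp(-N^{O(1)})$ on every rung, so $E(j,0)\le E_0=N^{O(1)}$.
Lemma~\ref{lem:crossover} gives
$E(j,\ell)\le(1-c)[E(j,\ell-1)+E(j-1,\ell)]$. Since
$\frac{1-c}{1-c/2}+\frac c2\le1$, induction yields
\begin{equation}\label{eq:error}
 E(j,\ell)\le E_0\,(2/c)^j\,(1-c/2)^\ell .
\end{equation}
By Pinsker's inequality, some $\ell=O(h\log N)$ brings the total
variation error of $\mathsf S(J,\ell)$ below any prescribed
$N^{-O(1)}$. The calls form a binary tree of depth at most $J+\ell$. It
has $N^{O(h)}$ nodes, and each of its $O(h\log N)$ layers takes time
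$O(\log N)$.

Finally, run $O(\log N)$ independent copies and return the first state
without defects. By Lemma~\ref{lem:rare} this is within $\varepsilon$
of $P_w$. Appendix~\ref{app:ladder} completes the proof of
Theorem~\ref{thm:ladder} with the base case, the estimate of $Z_w$, and
the treatment of precision.

\section{Sampling without counts and open problems}\label{sec:open}

As in \cite{JSV04,Ope26}, the scaling can be learned during an
annealing process. We add a complete graph of virtual edges and shrink
their weights, while keeping every vertex likely enough to use one
(Appendix~\ref{app:annealing}).

\begin{theorem}[No counts supplied]\label{thm:nocounts}
Let $G$ be any $n$-vertex graph with a perfect matching, and let
$\varepsilon\ge n^{-O(1)}$. In time $O(n\log^4n)$ on $n^{O(\log n)}$
processors one can sample a uniform perfect matching within total
variation $\varepsilon$, and estimate the number of perfect matchings
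within $1\pm\varepsilon$ with probability at least $1-\varepsilon$.
\end{theorem}

Two problems separate Theorem~\ref{thm:main} from an RNC sampler for
all graphs. The first is to compute a balanced scaling in
polylogarithmic time. For bipartite graphs this is now equivalent to
approximating the permanent in RNC. The second is to remove the factor
$h$ from the exponent in Theorem~\ref{thm:ladder}, which would put the
sampling of all planar perfect matchings in RNC.

\begin{thebibliography}{99}\small
\bibitem{ABC25} N. Anari, C. Baronio, CJ Chen, A. Haqi, F. Koehler,
A. Li, and T.-D. Vuong. Parallel sampling via autospeculation.
arXiv:2511.07869, 2025.
\bibitem{ABTV23} N. Anari, C. Burgess, K. Tian, and T.-D. Vuong.
Quadratic speedups in parallel sampling from determinantal
distributions. \emph{SPAA}, 2023.
\bibitem{AGR24} N. Anari, R. Gao, and A. Rubinstein. Parallel sampling
via counting. \emph{STOC}, 2024.
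\bibitem{AHL23} N. Anari, Y. Huang, T. Liu, T.-D. Vuong, B. Xu, and
K. Yu. Parallel discrete sampling via continuous walks. \emph{STOC},
2023.
\bibitem{CS18} P. Caputo and A. Sinclair. Entropy production in
nonlinear recombination models. \emph{Bernoulli} 24, 2018.
\bibitem{Csa76} L. Csanky. Fast parallel matrix inversion algorithms.
\emph{SIAM J. Comput.} 5, 1976.
\bibitem{HKL26} D. G. Harris, V. Kolmogorov, H. Liu, Y. Yin, and
Y. Zhang. Near-optimal parallel approximate counting via sampling.
arXiv:2604.01263, 2026.
\bibitem{Hua26} H. Huang. Shared randomness and parallel rounds in
permutation sampling. arXiv preprint, November 2026.
\bibitem{JS89} M. Jerrum and A. Sinclair. Approximating the permanent.
\emph{SIAM J. Comput.} 18, 1989.
\bibitem{JSV04} M. Jerrum, A. Sinclair, and E. Vigoda. A
polynomial-time approximation algorithm for the permanent of a matrix
with nonnegative entries. \emph{J. ACM} 51, 2004.
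\bibitem{JVV86} M. Jerrum, L. Valiant, and V. Vazirani. Random
generation of combinatorial structures from a uniform distribution.
\emph{Theoret. Comput. Sci.} 43, 1986.
\bibitem{Kas67} P. W. Kasteleyn. Graph theory and crystal physics. In
\emph{Graph Theory and Theoretical Physics}, Academic Press, 1967.
\bibitem{Kaz94} N. Kazamaki. \emph{Continuous Exponential Martingales
and BMO}. Lecture Notes in Mathematics 1579, Springer, 1994.
\bibitem{LM26} C. Liu and B. Meng. A simplified proof of the FPRAS for
counting perfect matchings. arXiv:2610.26803, 2026.
\bibitem{McQ13} C. McQuillan. Approximating Holant problems by winding.
arXiv:1301.2880, 2013.
\bibitem{MY26} T. Miao and Y. Yin. Sampling matchings in near-linear
time. arXiv:2609.21936, 2026.
\bibitem{MVV87} K. Mulmuley, U. Vazirani, and V. Vazirani. Matching is
as easy as matrix inversion. \emph{Combinatorica} 7, 1987.
\bibitem{Ope26} OpenAI. A fully polynomial randomized approximation
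scheme for perfect matchings in general graphs. Preprint,
github.com/openai/math, September 2026.
\bibitem{RSW92} Y. Rabinovich, A. Sinclair, and A. Wigderson. Quadratic
dynamical systems. \emph{FOCS}, 1992.
\bibitem{Rui01} D. Ruiz. A scaling algorithm to equilibrate both rows
and columns norms in matrices. Technical report, Rutherford Appleton
Laboratory, 2001.
\bibitem{SVW18} D. \v{S}tefankovi\v{c}, E. Vigoda, and J. Wilmes. On
counting perfect matchings in general graphs. \emph{LATIN}, 2018.
\bibitem{STW16} S. Straub, T. Thierauf, and F. Wagner. Counting the
number of perfect matchings in $K_5$-free graphs. \emph{Theory Comput.
Syst.} 59, 2016.
\bibitem{SW86} R. H. Swendsen and J.-S. Wang. Replica Monte Carlo
simulation of spin-glasses. \emph{Phys. Rev. Lett.} 57, 1986.
\bibitem{Ten95} S.-H. Teng. Independent sets versus perfect matchings.
\emph{Theoret. Comput. Sci.} 145, 1995.
\bibitem{Vaz89} V. Vazirani. NC algorithms for computing the number of
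perfect matchings in $K_{3,3}$-free graphs and related problems.
\emph{Inform. and Comput.} 80, 1989.
\bibitem{Vio12} E. Viola. The complexity of distributions. \emph{SIAM
J. Comput.} 41, 2012.
\end{thebibliography}

\appendix

\section{Entropy contraction for crossovers}\label{app:crossover}

This appendix proves Lemma~\ref{lem:crossover}. Throughout, $O(\cdot)$
hides absolute constants.

\subsection{Part of a chain rule under a change of measure}

Let $P'\ll P$ be laws of a finite sequence $(\xi_1,\ldots,\xi_L)$ over
a finite alphabet. Write $\mathcal F_t$ for its first $t$ terms, and
$p_t,p'_t$ for the conditional laws of $\xi_t$ given
$\mathcal F_{t-1}$. For $I\subseteq[L]$ put
\[
 D_I(P'\Vert P)=\E_{P'}\sum_{t\in I}D(p'_t\Vert p_t),
\]
so that $D_{[L]}=D$. The next lemma says that this partial sum is
stable when both laws are reweighted by one function close to $1$. It
is an entropic relative of the stability of martingale norms under
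Girsanov transformations \cite{Kaz94}.

\begin{lemma}\label{lem:change}
There is an absolute constant $C_1\ge1$ with the following property.
Let $\beta$ be a function of the sequence with
$|\beta-1|\le\gamma\le1/10$ and $\E_P\beta=\E_{P'}\beta=1$. Put
$Q=\beta P$ and $Q'=\beta P'$. Then for every $I$,
\[
 D_I(P'\Vert P)\le C_1D_I(Q'\Vert Q)+C_1\gamma^2D(P'\Vert P).
\]
\end{lemma}

\begin{proof}
Unmarked expectations are under $P'$, and $\Delta x_t=x_t-x_{t-1}$. Put
$k_t=D(p'_t\Vert p_t)$ and $H=\E\sum_tk_t=D(P'\Vert P)$. Define
\[
 b_t=\E_P[\beta\mid\mathcal F_t],\quad
 b'_t=\E_{P'}[\beta\mid\mathcal F_t],\quad
 d_t=b'_t-b_t,\quad r_t=\log(b'_t/b_t).
\]
Then $d_0=d_L=0$, $|d_t|\le2\gamma$, and $|\Delta r_t|\le1$. The
conditional laws under $Q$ and $Q'$ are $q_t=p_tb_t/b_{t-1}$ and
$q'_t=p'_tb'_t/b'_{t-1}$.

\emph{One step.} Let $\Phi(u)=u\log u-u+1$. If $v=ue^s$ with $|s|\le1$,
then
\[
 \Phi(u)=O\bigl(\Phi(v)+us^2\bigr).
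\]
Indeed, for $v\notin[1/10,10]$ we have $\Phi(u)=O(\Phi(v))$. For $v$ in
this interval, $u$ is bounded above and below, and $\Phi(u)$ and
$\Phi(v)$ are comparable to $(\log u)^2$ and $(\log v)^2$. Apply this
with $u=p'_t/p_t$, $v=q'_t/q_t$, and $s=\Delta r_t$; where $p'_t=0$,
both $u$ and $v$ vanish. Sum against $p_t\le2q_t$, and then average
over histories using $P'\le2Q'$. The result is
\begin{equation}\label{eq:onestep}
 D_I(P'\Vert P)=O\Bigl(D_I(Q'\Vert Q)+\E\sum_t(\Delta r_t)^2\Bigr).
\end{equation}
We have $r=-\log(1-d/b')$. Changing first $b'$ and then $d$ gives
$|\Delta r_t|=O(|d_{t-1}||\Delta b'_t|+|\Delta d_t|)$. It therefore
suffices to show $S+U=O(\gamma^2H)$, where
\[
 S=\E\sum_t(\Delta d_t)^2,\qquad
 U=\E\sum_td_{t-1}^2(\Delta b'_t)^2 .
\]
We bound both by
$\Gamma=\E\sum_t|d_{t-1}|\,\bigl|\E[\Delta d_t\mid\mathcal F_{t-1}]\bigr|$.

\emph{Summation by parts.} The increments of $d^2$ sum to zero, so
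\[
 S=-2\,\E\sum_td_{t-1}\Delta d_t\le2\Gamma .
\]
The process $a_t=b'_t-1$ is a $P'$-martingale with $|a_t|\le\gamma$.
The increments of $d^2a^2$ also sum to zero, and
$\Delta(d^2)_t\ge2d_{t-1}\Delta d_t$. Hence
\begin{align*}
 U&=\E\sum_td_{t-1}^2\,\Delta(a^2)_t
   =-\E\sum_ta_t^2\,\Delta(d^2)_t\\
  &\le-2\,\E\sum_ta_{t-1}^2d_{t-1}\Delta d_t
      -2\,\E\sum_t\Delta(a^2)_t\,d_{t-1}\Delta d_t
   \le2\gamma^2\Gamma+4\gamma\sqrt{US}.
\end{align*}
The last step uses $|\Delta(a^2)_t|\le2\gamma|\Delta b'_t|$ and
Cauchy--Schwarz. Since $4\gamma\sqrt{US}\le U/2+8\gamma^2S$, we obtain
$U\le36\gamma^2\Gamma$. As $\Delta b_t=\Delta b'_t-\Delta d_t$, it
follows that
\begin{equation}\label{eq:weighted}
 \E\sum_td_{t-1}^2(\Delta b_t)^2\le2U+8\gamma^2S\le88\gamma^2\Gamma .
\end{equation}

\emph{The drift.} Since $b$ is a $P$-martingale and $b'$ is a
$P'$-martingale,
$\E[\Delta d_t\mid\mathcal F_{t-1}]=\sum_\xi(p_t-p'_t)\Delta b_t$.
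Write
\[
 p_t-p'_t=(\sqrt{p_t}-\sqrt{p'_t})^2
          +2\sqrt{p'_t}\,(\sqrt{p_t}-\sqrt{p'_t}),
\]
and recall that $\sum_\xi(\sqrt{p_t}-\sqrt{p'_t})^2\le k_t$. With
$|\Delta b_t|\le2\gamma$ this gives
\[
 \bigl|\E[\Delta d_t\mid\mathcal F_{t-1}]\bigr|
 \le2\gamma k_t+2\sqrt{k_t\,\E[(\Delta b_t)^2\mid\mathcal F_{t-1}]}.
\]
Multiply by $|d_{t-1}|$ and sum. Cauchy--Schwarz and
\eqref{eq:weighted} yield
\[
 \Gamma\le4\gamma^2H+2\sqrt{88\gamma^2H\Gamma}
       \le180\gamma^2H+\Gamma/2 .
\]
Thus $\Gamma\le360\gamma^2H$ and $S+U=O(\gamma^2H)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:crossover}}

Choose a rational $\delta>0$ such that $\gamma=3\delta$ satisfies
$\gamma\le1/10$ and $C_1\gamma^2\le1/2$. Then $|\beta_C-1|\le\gamma$ by
\eqref{eq:beta}.

Let $R=\mu\otimes\sigma$, and let $R'$ be the joint law of the two
outputs, which we now denote by $(X,Y)$. Call two pairs equivalent if
one arises from the other by exchanging some components. Within a
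class, $R$ is a product over the components, and the crossover
resamples from this conditional law. Therefore $R$ is preserved, and
the density $R'/R$ is constant on each class. Data processing gives
\[
 H:=D(R'\Vert R)\le D(\mu'\Vert\mu)+D(\sigma'\Vert\sigma).
\]
By the chain rule, $H=D(\mu''\Vert\mu)+H_Y$ with
$H_Y=\E_{R'}D(R'_{Y\mid X}\Vert\sigma)$. We show that
$H\le(2+2C_1)H_Y$, which proves the lemma with any rational
$c\le1/(2+2C_1)$.

\emph{The exploration.} Fix orders on the vertices and edges. To
\emph{reveal} an edge is to announce its bits in both $X$ and $Y$. We
reveal all edges in blocks. A block begins with the first unrevealed
edge. Then, as long as some vertex is incident to exactly one revealed
edge on which $X$ and $Y$ disagree, we take the first such vertex and
reveal its first unrevealed edge. Such an edge exists because every
vertex sees zero or two disagreements. The block ends when no such
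vertex is left.

The disagreeing edges of a block form one whole component, or none. The
next edge and the end of a block depend only on which revealed edges
disagree. In particular, they do not change when a component is
exchanged.

Let $(x_t,y_t)$ be the bits revealed at step $t$, and let $\mathcal G_t$
be the history before that step. Under $R$, given $\mathcal G_t$, these
two bits are independent. The law $\sigma_t$ of $y_t$ is that under
$\sigma$ given the revealed bits of $Y$. Put
\[
 \ell_t=D\bigl(R'(y_t\in\cdot\mid\mathcal G_t,x_t)\,\Vert\,\sigma_t\bigr).
\]
For fixed $X$ the exploration is a decision tree that reads all of $Y$.
The chain rule along this tree, followed by convexity, gives
\begin{equation}\label{eq:speaker}
 H_Y=\E_{R'}\sum_t
 D\bigl(R'(y_t\in\cdot\mid\mathcal G_t,X)\,\Vert\,\sigma_t\bigr)
 \ge\E_{R'}\sum_t\ell_t .
\end{equation}

\emph{One block.} Condition on a history of positive $R'$-probability
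at the start of a block. Record the block as
$\tau=(y_1,x_1,y_2,x_2,\ldots)$, padded with blanks to a fixed even
length. Let $P$ and $P'$ be its conditional laws under $R$ and $R'$,
and let $\Lambda$ be the conditional expectation under $R'$ of the sum
of $\ell_t$ over the block.

Let $\bar\tau$ be obtained by interchanging every $x_t$ with $y_t$.
Exchanging the component of the block is a bijection from the pairs
with record $\tau$ to those with record $\bar\tau$. It preserves
$R'/R$ and multiplies $R$ by $\beta(\tau)=\beta_C$; if the block has no
component, put $\beta(\tau)=1$. Consequently
\[
 Q(\tau):=P(\bar\tau)=\beta(\tau)P(\tau),\qquad
 Q'(\tau):=P'(\bar\tau)=\beta(\tau)P'(\tau).
\]
Both are probability distributions, so Lemma~\ref{lem:change} applies.

The odd terms of $\tau$ are the bits $y_t$, revealed before $x_t$.
Convexity gives $D_{\rm odd}(P'\Vert P)\le\Lambda$. Under $Q$ and $Q'$
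the even terms are distributed as the bits $y_t$ are under $P$ and $P'$
when revealed after $x_t$. Thus $D_{\rm even}(Q'\Vert Q)=\Lambda$.
Lemma~\ref{lem:change} now gives
\[
 D(P'\Vert P)=D_{\rm odd}(P'\Vert P)+D_{\rm even}(P'\Vert P)
 \le\Lambda+C_1\Lambda+\tfrac12D(P'\Vert P).
\]
Hence $D(P'\Vert P)\le(2+2C_1)\Lambda$. Average over the histories and
sum over the blocks. The left sides add up to $H$ by the chain rule,
and the right sides to at most $(2+2C_1)H_Y$ by \eqref{eq:speaker}.
\qed

\section{Scalings and tree certificates}\label{app:trees}

\subsection{Proof of Proposition~\ref{prop:balance}}

Put $a_{uv}=\lceil\log_2\hat g(u,v)\rceil$, with the value $-\infty$
when $\hat g(u,v)=0$. The row maxima $r_u=\max_va_{uv}$ are finite
because $\sum_vw_{uv}g_w(u,v)=1$, and $|r_u|=O(N)$. Repeat the update
\[
 a_{uv}\leftarrow a_{uv}-(r_u+r_v)/2 .
\]
Since $a_{uv}\le\min\{r_u,r_v\}$, all entries are nonpositive after an
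update. From then on, the entry attaining $r_u$ becomes
$(r_u-r_v)/2\ge r_u/2$. After $O(\log N)$ updates all row maxima
therefore lie in $[-1,0]$. Let $s_u$ be the sum of the values $r_u/2$
used, and put $y_u=2^{\lceil s_u\rceil}$. The row maxima of
$\hat g(u,v)/(y_uy_v)$ lie in $[1/16,1]$, so $w^y$ is $16N$-balanced.
Each update takes time $O(\log N)$. \qed

\subsection{Holes at the ends of a heavy path}

For weights $a$ and a hole weight $x>0$, put
$\Xi_a=\sum_Sx^{|S|}Z_a(S)$. Draw a matching $M$ with probability
$a(M)x^{\#\text{holes}}/\Xi_a$. Let $m_u$ be the probability that $u$
is a hole, and $m_{uv}$ the probability that both $u$ and $v$ are.
Given that $u$ is a hole, let $\nu_u$ be the law of the set of the
other holes.

\begin{lemma}\label{lem:heavy}
Suppose that $m_u\ge m>0$ for every $u$. If $a_{uv}>0$, then
$\TV(\nu_u,\nu_v)\le x^2/(m^2a_{uv})$. If distinct vertices $u,v$ are
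joined by a path whose weights are all at least $b>0$, then
$m_{uv}\le nx^2/(m^2b)$.
\end{lemma}

\begin{proof}
Take independent matchings $X$ and $Y$, conditioned to have holes at
$u$ and at $v$ respectively. Call the pair \emph{good} if
$X\triangle Y$ has a component that is a path from $u$ to $v$.
Exchanging this path and then interchanging the two matchings is a
weight-preserving involution on good pairs. It interchanges the holes
of $X$ other than $u$ with the holes of $Y$ other than $v$. Hence
$\TV(\nu_u,\nu_v)$ is at most the probability that the pair is not
good.

For a pair that is not good, do nothing if $u$ is a hole of $Y$.
Otherwise exchange the path starting at $u$; it avoids $v$, which has
degree at most one in $X\triangle Y$. This map preserves weight, and
the second matching of its image has holes at both $u$ and $v$. It is
injective, since the first matching shows which case occurred. The
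probability of not being good is thus at most $m_{uv}/(m_um_v)$. Adding
the edge $uv$ shows that $m_{uv}\le x^2/a_{uv}$, which proves the first
claim.

For the second, the triangle inequality along a simple path gives
$\TV(\nu_u,\nu_v)\le nx^2/(m^2b)$. The event that the set contains $v$
has probability zero under $\nu_v$ and probability
$m_{uv}/m_u\ge m_{uv}$ under $\nu_u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tree}}

We may take $K=16N$. Put
\[
 x=\frac1{nK},\qquad m=\frac{x^2}{4K},\qquad \eta=\frac{m^2}{4n^3}.
\]

\emph{Holes are rare.} Superpose a perfect matching and a matching with
hole set $S$, and exchange the path starting at a fixed $u\in S$. It
ends at another vertex of $S$, so
\[
 Z_w(S)\,Z_w\le\sum_{v\in S\setminus\{u\}}
 Z_w(\{u,v\})\,Z_w(S\setminus\{u,v\}).
\]
By induction and \eqref{eq:balanced}, $Z_w(S)/Z_w$ is at most
$K^{|S|/2}$ times the number of pairings of $S$. Therefore
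\begin{equation}\label{eq:holes}
 \Xi_w\le(1+x^2K)^{\binom n2}Z_w\le2Z_w .
\end{equation}

\emph{Completion.} The \emph{bottleneck} of $u$ and $v$ is the maximum,
over paths joining them, of the least weight on the path. Let $B_{uv}$
be the least member of $\{1,4,4^2,\ldots\}$ that is at least this
bottleneck. Then $w\le B$, and $B_{uv}\ge\min\{B_{uz},B_{zv}\}$ for
distinct $u,v,z$.

Consider the weights $a=w+tB$, and let $t_*>0$ be the time at which
$\Xi_{w+tB}=2\Xi_w$. For $t\le t_*$, \eqref{eq:balanced} and
\eqref{eq:holes} give
\[
 m_u\ge\frac{x^2\max_vZ_w(\{u,v\})}{4Z_w}\ge m .
\]
If $B_{uv}>1$, some path from $u$ to $v$ has all weights above
$B_{uv}/4$, and Lemma~\ref{lem:heavy} gives
$B_{uv}m_{uv}/x^2\le4n/m^2$. For $B_{uv}=1$ this bound holds because
$m\le x$. Hence
\[
 \frac{d}{dt}\log\Xi_{w+tB}=\sum_{\{u,v\}}\frac{B_{uv}m_{uv}}{x^2}
 \le\frac{2n^3}{m^2}\qquad(0\le t\le t_*).
\]
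As $\log2>1/2$, it follows that $t_*>\eta$. Thus
\begin{equation}\label{eq:completion}
 Z_{w+\eta B}\le\Xi_{w+\eta B}\le2\Xi_w\le4Z_w .
\end{equation}

\emph{The tree.} The sets $\{u\}\cup\{z:B_{uz}\ge B_{uv}\}$, for
$u\ne v$, form a laminar family that contains $V$. With the singletons
as leaves they form a rooted tree with fewer than $n$ internal nodes.
Label each internal node by the least value of $B$ on its pairs, and
each leaf by $b^*=\max B$. The least common ancestor of $u$ and $v$
then has label $B_{uv}$. For a link whose parent has label $b$ and
whose child has label $b'$, put $\theta_f=\sqrt{b/b'}$. This is a power
of two in $(0,1]$, and $\theta_{uv}=B_{uv}/b^*$. By
\eqref{eq:completion} we have a certificate for $w/b^*$ with slack
$\eta$. Repeated max--min squaring computes $B$ in time $O(\log^2N)$,
and the tree can be read off from $B$.

\emph{Bipartite supports.} The two sides have equal size. If $uv$ is an
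edge, the other holes have an excess on the side of $v$ under $\nu_u$,
and on the side of $u$ under $\nu_v$. So $\TV(\nu_u,\nu_v)=1$, and
Lemma~\ref{lem:heavy} at $t=0$ gives $w_{uv}\le x^2/m^2$. Thus
$b^*=N^{O(1)}$. Since $B\ge1$, \eqref{eq:completion} shows that the
star with all $\theta_f=1$ certifies $w/b^*$ with slack $\eta/b^*$.
\qed

\section{Wires, defects, and the ladder}\label{app:ladder}

\subsection{Proof of Lemma~\ref{lem:rare}}

A \emph{segment} is a wire together with a subpath of its route in $T$,
with at least one link. Its weight is the product of its
$\theta_{e,f}$, times $\lambda_*$ for each end at an internal node.
There are at most $\binom n2(n+1)(n+2)\le n^4$ oriented segments. A
state is determined by the segments formed by its maximal runs of ones,
and its weight is the product of their weights.

In a state, each leaf is the end of exactly one segment, and each
internal node is the end of an even number. Pair the ends at each
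internal node by a fixed rule. The segments then form $n/2$ open
chains, which pair up the leaves, and some closed chains. Summing over
all collections of chains, whether or not they come from a state, gives
\[
 \mathcal W_{\lambda_*}\le Z_{\tilde w}\,e^{L},
\]
where $\tilde w_{uv}$ is the total weight of all open chains from $u$
to $v$, and $L$ is the total weight of all closed chains.

An open chain from $u$ to $v$ with one segment is the whole wire and
has weight $w_{uv}$. There are at most $n^{4(j+1)}\le n^{8j}$ such
chains with $j+1\ge2$ segments. Each covers the path from $u$ to $v$ in
$T$, so its weight is at most $\lambda_*^{2j}\theta_{uv}$. Hence
\[
 \tilde w_{uv}\le w_{uv}+\theta_{uv}\sum_{j\ge1}(n^8\lambda_*^2)^j
 \le w_{uv}+\eta\theta_{uv}.
\]
Similarly $L\le\sum_{j\ge1}(n^4\lambda_*^2)^j\le1/3$. By
\eqref{eq:certificate}, $\mathcal W_{\lambda_*}\le4e^{1/3}Z_w\le8Z_w$.
The states without defects have total weight $Z_w$. \qed

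\subsection{Proof of Lemma~\ref{lem:adjacent}}

Suppose that the step changes the nodes of rank $i$, and call them
\emph{active}. Nodes of smaller rank have $\lambda_a=1$ on both rungs
and are \emph{open}. Nodes of larger rank have $\lambda_a=\lambda_*$ on
both rungs and are \emph{closed}.

A parity constraint on many bits can be imposed by a path of parity
vertices of degree at most three. The new edges carry the partial sums
and have weight one. We call this a \emph{parity chain}. The network
has an edge of weight $\theta_{e,f}$ for each bit $s_{e,f}$, with one
endpoint for each end of the link $f$. These endpoints are attached as
follows.
\begin{itemize}
\item At a leaf, one vertex requires exactly one bit of its link to
equal $1$.
\item At an open node, each incident link has its own parity chain,
which imposes (S2) on that link.
\item At an active or closed node $a$, each wire $e$ passing through
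$a$ along links $f,f'$ has a vertex imposing
$s_{e,f}\oplus s_{e,f'}\oplus d_{e,a}=0$. The new edge $d_{e,a}$ has
weight $\lambda_a$. If $a$ is closed, a parity chain requires
$\sum_ed_{e,a}$ to be even. If $a$ is active, the edges $d_{e,a}$ are
dangling.
\end{itemize}
Every state extends uniquely to a solution, by prefix sums modulo two,
and the extension has the same weight.

Conversely, take a solution. Condition (S1) holds, and so does (S2) on
each link incident to a leaf or an open node. Split $T$ into subtrees
at the open nodes. By the definition of a ranking, each subtree has at
most one active node. Root it at that node, or anywhere if there is
none. The parities prescribed on the links around a node sum to $n$,
which is even. So at a closed node, if all links but one satisfy (S2),
the even number of defects forces (S2) on the last. Induction toward
the root gives (S2) on every link, and the solution comes from a state.

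The weights for $\pi_j$ and $\pi_{j-1}$ differ only on the dangling
edges, and there by the factor $1+\delta$. \qed

\subsection{Completing the proof of Theorem~\ref{thm:ladder}}

\emph{The first rung.} At $\lambda\equiv1$ the weight factors over the
links. A link at a leaf chooses one wire with probability proportional
to $\theta_{e,f}$. On any other link, the total weight of the
assignments of a given parity to any set of bits is
\[
 \tfrac12\Bigl[\prod_e(1+\theta_{e,f})\pm\prod_e(1-\theta_{e,f})\Bigr].
\]
This gives $\mathcal W_1$ exactly. It also gives the transition
probabilities of the partial parities, which form a two-state Markov
chain. These numbers are computed once, in time $O(\log^2N)$. To sample
the chain, draw a random transition map for each position and compose
the maps by parallel prefix.

\emph{Counting.} Subdivide each step of the ladder into $O(n^3)$ steps
that change the active weights by a factor at most $1+n^{-3}$. Each
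intermediate distribution is $\delta$-adjacent to the preceding rung.
It can therefore be made the last rung of a shortened ladder and
sampled by \eqref{eq:error}. A state has at most $n^3$ defects. For
consecutive intermediate vectors $\lambda\ge\lambda'$, the ratio
$\mathcal W_{\lambda'}/\mathcal W_\lambda$ is thus the mean under
$\pi_\lambda$ of $W_{\lambda'}/W_\lambda\in[1/e,1]$. Also
$Z_w/\mathcal W_{\lambda_*}$ is the probability under $\pi_J$ of having
no defect, which is at least $1/8$. By Hoeffding's inequality,
$N^{O(1)}$ independent samples estimate all these quantities accurately
enough that their product with $\mathcal W_1$ lies in
$(1\pm\varepsilon)Z_w$, except with probability $\varepsilon/2$. All
samples are drawn in parallel, each with error $N^{-O(1)}$.

\emph{Precision.} The algorithm makes $N^{O(h)}$ random choices, each
from an explicit rational distribution on polynomially many outcomes.
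Using $O(h\log N)$ fair bits for each changes the law of the whole
execution by at most any prescribed $N^{-O(1)}$. \qed

\section{Learning the scaling}\label{app:annealing}

This appendix proves Theorem~\ref{thm:nocounts}. Let $w$ be the
adjacency matrix of $G$. For $z\in(0,\infty)^V$, add a \emph{virtual}
edge of weight $z_uz_v$ to every pair. The total weight of the perfect
matchings becomes
\[
 \mathcal Z(z)=\sum_S(|S|-1)!!\;Z_w(S)\prod_{v\in S}z_v,
 \qquad(-1)!!=1,
\]
where $S$ is the set of vertices on virtual edges. Let $q_u(z)$ be the
probability that $u\in S$. After scaling by $1/z$, the two-hole ratio
of $u,v$ is the probability that the virtual edge $uv$ is used. Its
maximum over $v$ lies in $[q_u(z)/n,1]$. So whenever all $q_u(z)$ are
at least $n^{-O(1)}$, Theorem~\ref{thm:main}(ii) applies. We can then
sample, declare each sampled edge virtual with its conditional
probability, and estimate every $q_u(z)$ within a factor two.

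\begin{lemma}\label{lem:stable}
If $z$ and $z'$ agree within a factor $\kappa$ in every coordinate,
then $q_u(z)\le n\kappa^2q_u(z')$.
\end{lemma}

\begin{proof}
Consider pairs $(M,M')$ of matchings of $G$, weighted as in
$\mathcal Z(z)\mathcal Z(z')$, in which $u$ is a hole of $M$. Exchange
the path starting at $u$, unless $u$ is also a hole of $M'$. This is an
injection into the pairs in which $u$ is a hole of the second matching.
At most two holes change sides, which costs a factor at most
$\kappa^2$. The product of the double factorials decreases by a factor
at most $n$.
\end{proof}

Put $q_*=2^{-20}n^{-5}$. We maintain $q_u(z)\ge q_*$ for every $u$.
Start from $z\equiv1$, where $q_u\ge1/2$ and
$\mathcal Z(z)/Z_w\le(2n)^{n/2}$. Each round has two steps.
\begin{enumerate}
\item Halve $z$. This divides $\mathcal Z(z)-Z_w$ by at least four, and
Lemma~\ref{lem:stable} leaves $q_u\ge q_*/(4n)$.
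\item Obtain estimates $\hat q_u$ within a factor two. Multiply $z_u$
by the least power of two $\kappa_u\ge1$ with
$\kappa_u\hat q_u\ge4q_*$.
\end{enumerate}
In the second step $\kappa_u\le64n$, and $\kappa_u>1$ only if
$q_u\le8q_*$. Interpolate by $z_u(s)=z_u\kappa_u^s$ for $0\le s\le1$.
Lemma~\ref{lem:stable} gives
\[
 \frac d{ds}\log\mathcal Z(z(s))=\sum_uq_u(z(s))\log\kappa_u
 \le n\cdot n(64n)^2\cdot8q_*\cdot\log(64n)\le\frac1{16}.
\]
The second step thus multiplies $\mathcal Z$ by at most $1.07$. It
multiplies the weight of the event $u\in S$ by at least $\kappa_u$, and
$\kappa_uq_u\ge2q_*$. Hence $q_u\ge q_*$ holds again.

A round replaces $\rho=\mathcal Z(z)/Z_w$ by at most $1.07(3+\rho)/4$.
After $O(n\log n)$ rounds we have $\rho\le2$, and all weights still
have $n^{O(1)}$ bits. A sample now avoids the virtual edges with
probability $1/\rho\ge1/2$, and given this event it is uniform on the
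perfect matchings of $G$. The first such outcome among $O(\log n)$
independent samples is the required sample. Multiplying estimates of
$1/\rho$ and of $\mathcal Z(z)$ gives the required count.

Each round takes time $O(\log^3n)$ on $n^{O(\log n)}$ processors. Run
every call with a sufficiently small inverse-polynomial error. A union
bound over the polynomially many calls completes the proof. \qed

\end{document}
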